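\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Constructibility of compact Coxeter polyhedra]{Constructibility of compact Coxeter polyhedra in Lobachevsky spaces of dimension at least $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polyhedron is called \textit{constructible} over a field $K$ if the exponentials of its edge lengths and angles can be obtained from $K$ by successively extracting square roots. We prove that all compact hyperbolic Coxeter polyhedra of dimension at least $4$ are constructible over one and the same number field. It follows that only finitely many of their ground fields have odd degree, and that if $\pi/m$ is a dihedral angle of such a polyhedron, then, up to a bounded factor, $m$ is the product of a power of $2$ and distinct Fermat primes.
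\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
We regard the \textit{Lobachevsky space} $\LL^n$ as a sheet of the hyperboloid $(x,x)=-1$ in the Minkowski space $\EE^{n,1}$. All polyhedra in this paper are convex and compact. Their faces of codimension $1$ and $2$ are called \textit{facets} and \textit{ridges}. A polyhedron is \textit{acute-angled} if none of its dihedral angles is obtuse. It is a \textit{Coxeter polyhedron} if each of them equals $\pi/m$ for an integer $m\geqslant2$. Coxeter polyhedra are the fundamental domains of cocompact discrete reflection groups.

The \textit{ground field} of a Coxeter polyhedron is generated by the cyclic products of the entries of the Gram matrix of its unit normals. It coincides with the adjoint trace field of the reflection group, and so is a commensurability invariant (E.\,B.~Vinberg, 1971, see \cite{Vin71}).

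In 1984, Vinberg \cite{Vin84} showed that compact Coxeter polyhedra can exist only for $n\leqslant29$. The arithmetic ones fall into finitely many commensurability classes (2007--2008, see \cite{Nik07,ABSW}), and hence have finitely many ground fields. For quasi-arithmetic polyhedra the finiteness of the set of ground fields is known when $n\geqslant14$ (see \cite{Vin84,DK}).

Much less is known without arithmetic assumptions. There are infinitely many compact Coxeter polyhedra in each dimension $2\leqslant n\leqslant6$ (D.~Allcock, 2006, see \cite{All}), and infinitely many commensurability classes of them for $n=4,5$ (N.~Bogachev, S.~Douba and J.~Raimbault, 2023, see \cite{BDR}). The paper \cite{BDR} records two open questions for $n\geqslant4$: can the dihedral angles be arbitrarily small, and are there infinitely many ground fields? For $n=2,3$ every angle $\pi/m$ occurs. In dimension $4$ there are examples with the angle $\pi/7$ and with an angle less than $\pi/10$ (A.~Burcroff, 2022, see \cite{Bur}); bounds on the angles of finite-volume polyhedra of large dimension were given by N.~Bredon (2025, see \cite{Bre}). V.~Emery and O.~Mila (2021, see \cite{EM}) found that gluing arithmetic pieces enlarges the ground field only by square roots. However, A.~Kolpakov (2026, see \cite{Kol}) exhibited non-cocompact reflection lattices in $\LL^4$ that do not belong to their class of pseudo-arithmetic groups.

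\subsection{Notation}\label{ss:not}
Let $P\subset\LL^n$ be an acute-angled polyhedron. We write

1)~$u_F$ for the unit outer normal to a facet $F$;

2)~$x_e=\exp\ell_e$, where $\ell_e$ is the length of an edge $e$;

3)~$\QQ(P)$ for the field generated by $i$, the numbers $x_e$, and the numbers $\exp(i\varphi)$, where $\varphi$ runs over the dihedral angles of all faces of dimension at least $2$, including $P$ itself. These $\varphi$ are called the \textit{angles} of $P$.

A complete flag of faces determines an orthonormal basis of $\EE^{n,1}$: its vertex, followed by the inner normal of each face in the next one. If two flags differ only in the vertex, then the transition matrix is rational in $x_e$, where $e$ is their edge. If they differ in one other face, it is rational in $i$ and $\exp(i\varphi)$ for an angle $\varphi$ at their vertex. In particular, $\QQ(P)$ contains the Gram matrix of $P$.

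\begin{definition}
The polyhedron $P$ is constructible over a field $K\subset\CC$ if $\QQ(P)$ lies in a finite tower of quadratic extensions of $K$.
\end{definition}

We use the following facts freely (see \cite{And1,And2,Vin85}). An acute-angled polyhedron is simple and its faces are acute-angled. Several facets meet if their hyperplanes do, and $(u_F,u_G)<-1$ for disjoint facets $F$, $G$. A three-dimensional acute-angled polyhedron is determined by its combinatorial type and dihedral angles.

\subsection{Main results}
We prove two theorems, which impose no condition on the arithmetic of the group or on its Coxeter diagram.

\begin{theorem}\label{t1}
There is a number field $K$ over which every compact Coxeter polyhedron in $\LL^n$, $n\geqslant4$, is constructible.
\end{theorem}

\begin{theorem}\label{t2}
The compact Coxeter polyhedra of all dimensions $n\geqslant4$ have the following properties.

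{\rm(i)} The odd parts of the degrees of their ground fields are bounded, and only finitely many of these fields have odd degree.

{\rm(ii)} There is an integer $m_0$ such that, whenever $\pi/m$ is a dihedral angle, $m$ divides $m_0\,2^ap_1\cdots p_r$ for some $a\geqslant0$ and some distinct Fermat primes $p_1,\dots,p_r$.
\end{theorem}

Thus both questions from \cite{BDR} have a negative answer up to extraction of square roots. We do not answer them completely: for instance, the angles $\pi/2^a$ are not excluded. Nor do we compute the field $K$.

The proof shows that a Galois automorphism of odd order over $K$ cannot change $P$. Among the facets that it changes we take the one farthest from an interior point. In this facet only a bounded number of edges are changed (\S\,\ref{s2}), which forces the volume to be preserved (\S\,\ref{s5}), and it remains to apply volume rigidity. The facets of a Coxeter polyhedron may have angles incommensurable with $\pi$, so that rigidity for lattices is not sufficient. The statement that we need is formulated in \S\,\ref{s3} and proved in \S\,\ref{s4}.

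\section{The outermost facet and narrow ridges}\label{s2}

Fix a finite set $\Theta\subset(0,\pi/2]$. A polyhedron is called \textit{admissible} if each of its dihedral angles belongs to $\Theta$ or has the form $\pi/m$. There is $c_0>0$ such that the inner product of any two unit normals of an admissible polyhedron is either zero or at least $c_0$ in absolute value.

In this section $P\subset\LL^4$ is admissible and $O$ is an interior point of $P$. We denote by $d(F)$ the distance from $O$ to the hyperplane of a facet $F$, so that $\sinh d(F)=-(O,u_F)$.

\subsection{The neighbours of a facet}
The use of the facet farthest from an interior point is due to V.\,V.~Nikulin \cite{Nik80}; see also \cite[\S\,2]{Bog} for an account and a version for edges. We need his observation in the following form.

\begin{lemma}\label{l:nik}
There is an absolute constant $N_0$ such that any facet $F$ is adjacent to at most $N_0$ facets $G$ with $d(G)\leqslant d(F)$.
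\end{lemma}

\begin{proof}
Let $p=(O+\sinh d(F)\,u_F)/\cosh d(F)$ be the projection of $O$ to the hyperplane of $F$. For every such $G$ we have $0\leqslant-(p,u_G)\leqslant2\tanh d(F)<2$. Hence the vectors $u_G$ lie in a ball of radius $3$ for the Euclidean form $(u,u)+2(u,p)^2$. Their pairwise inner products are non-positive, so their mutual distances in this form are at least $\sqrt2$.
\end{proof}

\subsection{Ridges with a small angle}

\begin{lemma}\label{l:pol}
There are $c>0$ and $m_1$ with the following property. Every admissible polygon $R$ has diameter at least $2c$. At most three lines of its sides pass within distance $c$ of a point $o\in R$, and if three do, then no two of them meet at an angle less than $\pi/m_1$.
\end{lemma}

\begin{proof}
Suppose that the second assertion fails along a sequence with $c\to0$ and $m_1\to\infty$. Keep $o$ fixed. Along a subsequence the normals converge to unit vectors of the Euclidean plane $o^\perp$ with non-positive inner products. Because of the gap $c_0$, normals that are orthogonal in the limit are eventually orthogonal. Four limit vectors must be $\pm u,\pm v$ with $u\perp v$, and we get two lines with two common perpendiculars. If there are three lines, two of which meet at an angle tending to $0$, we get a common perpendicular to two intersecting lines. Both are impossible.

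A polygon of diameter less than $c$ is therefore one of finitely many triangles. Decreasing $c$, we obtain the first assertion.
\end{proof}

Let $m_2\geqslant m_1$ be a large integer depending only on $\Theta$. A ridge of $P$ is called \textit{narrow} if its angle is less than $\pi/m_2$. A facet that meets a ridge but does not contain it is called \textit{transversal} to it.

\begin{lemma}\label{l:nar}
Let $R=F_1\cap F_2$ be a narrow ridge.

{\rm(i)} The transversal facets are orthogonal to $F_1$ and $F_2$.

{\rm(ii)} There is a chain $F_1,C_1,\dots,C_r,F_2$ of successively adjacent facets, $r\geqslant1$, such that $d(C_j)>d(G)$ for all $j$ and all facets $G$ meeting $R$.

{\rm(iii)} For each transversal facet $F$ one of the following holds:

{\rm(a)} every facet $C$ adjacent to $F$ and disjoint from $R$ has $d(C)>d(F)$;

{\rm(b)} at most three transversal facets $G$ have $d(G)\leqslant d(F)$, and if there are three, no two of them form a narrow ridge.
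\end{lemma}

\begin{proof}
Let $\theta$ be the angle at $R$. Write $\EE^{4,1}=\EE^{2,1}\oplus\EE^2$, where $\EE^2$ is spanned by $u_{F_1}$ and $u_{F_2}$, so that $R\subset\LL^2\subset\EE^{2,1}$. The inequalities $(w,u_{F_j})\leqslant0$ define a sector $S\subset\EE^2$ of angle $\theta$.

For a facet $C\ne F_1,F_2$, the component $v$ of $u_C$ in $\EE^2$ lies in $S$. Hence $|(v,u_{F_j})|\leqslant|v|\sin\theta$, and either $v=0$ or $|v|\geqslant c_0/\sin\theta$. The facet $C$ meets $R$ exactly when $|v|<1$. This proves (i), and shows that for $C$ disjoint from $R$
$$
u_C=ay+v,\qquad y\in\LL^2,\quad |v|^2=1+a^2,
$$
where $a>0$ is as large as we please when $m_2$ is large.

Write $O=\cosh b\cdot o+\sinh b\cdot w_0$, where $o\in\LL^2$ and $w_0\in S$ is a unit vector. By (i), $o\in R$. We have $\sinh d(F_j)<\cosh b$, and $\sinh d(G)=\cosh b\sinh t_G$ for transversal $G$, where $t_G$ is the distance from $o$ to the line of the side $G\cap R$. For $C$ disjoint from $R$,
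$$
\sinh d(C)\geqslant\cosh b\,\bigl(a\cosh\dist(o,y)-a-1\bigr).
$$
So, if $m_2$ is large enough, then for every $t\geqslant c$
\begin{equation}\label{e:far}
\dist(o,y)\geqslant t-1/a\quad\Longrightarrow\quad\sinh d(C)>\cosh b\cosh t.
\end{equation}

To prove (ii), let $x$ be a point of $R$ farthest from $o$, and put $t=\dist(o,x)$. Then $t\geqslant c$, and $t\geqslant t_G$ for all transversal $G$. For a unit vector $w\in S$ the vector $x+w$ is isotropic. Since $P$ is compact, $(x+w,u_C)>0$ for some facet $C$, which must be disjoint from $R$. This inequality gives $a\cosh\dist(x,y)<|v|$, whence $\dist(x,y)<1/a$. By \eqref{e:far}, $C$ is farther from $O$ than all facets meeting $R$.

If $(x+w,u_C)>0$ and $(x+w,u_{C'})\geqslant0$, then $C$ and $C'$ meet: otherwise $u_C+u_{C'}$ would be a positive multiple of a point of $\LL^4$. The open sets $\{w:(x+w,u_C)>0\}$ cover the unit arc of $S$, whose ends are orthogonal to $u_{F_1}$ and $u_{F_2}$. A chain of these sets joining the ends gives (ii).

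If $t_F<c$, then (iii)(b) follows from Lemma~\ref{l:pol}. Let $t_F\geqslant c$, and let $C$ be as in (a). Then $a|(y,u_F)|=|(u_C,u_F)|<1$, so $y$ is within distance $1/a$ of the line of $F\cap R$. It remains to apply \eqref{e:far} with $t=t_F$.
\end{proof}

\section{Volumes of representations}\label{s3}

Let $M$ be a closed oriented $3$-manifold with a smooth or a cone metric, $\Sigma\subset M$ a finite graph containing the singular set, and $M^\circ=M\setminus\Sigma$. Since $\Sigma$ has codimension $2$, there are cut-off functions $\zeta_k\to1$, compactly supported in $M^\circ$, with $\int|\nabla\zeta_k|^2\to0$.

We identify the group of orientation-preserving motions of $\LL^3$ with $\PGL_2(\CC)$. Let $\rho\colon\pi_1(M^\circ)\to\PGL_2(\CC)$ be a representation such that the local fundamental group at each point of $\Sigma$ has a fixed point in $\LL^3$. A \textit{section} is a section of the associated flat $\LL^3$-bundle over $M^\circ$, that is, an equivariant map from the universal cover to $\LL^3$. It is \textit{Lipschitz} if its differential is bounded. Such sections exist: glue local constant sections by a partition of unity in $\EE^{3,1}$ and normalize.

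\begin{definition}
The volume of $\rho$ is $\vol\rho=\int_M f^*\omega$, where $\omega$ is the volume form of $\LL^3$ and $f$ is a Lipschitz section.
\end{definition}

The geodesic homotopy between two Lipschitz sections shows that their forms differ by the differential of a bounded form. Testing against $\zeta_k$, we see that $\vol\rho$ does not depend on $f$.

The next lemma is a known consequence of the Schl\"afli formula (compare \cite{Dun,BCG}). We check it for our definition.

\begin{lemma}\label{l:const}
Let $\Sigma$ be a link, and let $\mathcal V$ be the variety of representations taking its meridians to rotations through prescribed angles $2\theta_j\in(0,\pi]$, that is, to elements with $\tr^2/\det=4\cos^2\theta_j$. Then $\vol$ is constant on each irreducible component of $\mathcal V$.
\end{lemma}

\begin{proof}
It suffices to consider a smooth path $\rho_t$ in $\mathcal V$. Choose a smooth family of sections $f_t$, and a function $\xi$ on the universal cover, with values in the Lie algebra of Killing fields, such that $\xi(\gamma x)=\operatorname{Ad}\rho_t(\gamma)\,\xi(x)+\dot\rho_t(\gamma)\rho_t(\gamma)^{-1}$. Near a component of $\Sigma$, conjugation makes the meridian independent of $t$. We may therefore take $f_t$ with values in its axis and $\xi$ with values in its centralizer, both depending only on the coordinate along $\Sigma$. The last property survives undoing the conjugation.

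A Killing field $\kappa$ satisfies $\iota_\kappa\omega=d\alpha(\kappa)$, where the $1$-form $\alpha(\kappa)$, dual to $-\frac14\operatorname{curl}\kappa$, depends on $\kappa$ equivariantly. Write $\xi=\sum\xi^a\kappa_a$ in a basis of Killing fields. Then
$$
\partial_t(f_t^*\omega)=d\beta,\qquad
\beta=f_t^*\bigl(\iota_{\dot f_t-\xi(f_t)}\omega\bigr)-\sum d\xi^a\wedge f_t^*\alpha(\kappa_a).
$$
Both $\dot f_t-\xi(f_t)$ and $d\xi$ are equivariant, so $\beta$ descends to $M^\circ$. It vanishes near $\Sigma$, where all the data depend on one coordinate. Now apply Stokes' theorem.
\end{proof}

\begin{theorem}\label{t3}
Let $M$ be the double of an acute-angled polyhedron in $\LL^3$, let $\Sigma$ be its $1$-skeleton, and let $\rho_0$ be the holonomy of $M^\circ$. Suppose that $\rho$ is conjugate to $\rho_0$ on the local fundamental group of each vertex. Then $\vol\rho\leqslant\vol M$, and equality holds only if $\rho$ is conjugate to $\rho_0$.
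\end{theorem}

For Coxeter polyhedra this is the volume rigidity theorem of Gromov, Thurston and Goldman (see \cite{Dun}). As in the work of G.~Besson, G.~Courtois and S.~Gallot \cite{BCG}, we look for a section whose Jacobian is at most about $1$. We obtain it by minimizing a smoothed sum of the singular values of the differential. For surfaces, this sum was used as an energy by F.~Bonsante, G.~Mondello and J.-M.~Schlenker \cite{BMS}.

\section{Sections of small Jacobian and proof of Theorem~\ref{t3}}\label{s4}

Fix a smooth Lipschitz section $f_0$. For a section $f$ put $h=h(f)=\cosh\dist(f,f_0)$; we call $f$ \textit{bounded} if $h$ is bounded. Let $E=f^*T\LL^3$, let $\tau=\dv df$ be the tension field, and let $Y=hf-f_0$ be the gradient of $h$ along the fibre. Then
\begin{equation}\label{e:Y}
|Y|\leqslant h,\qquad\nabla Y=h\,df+O(h),\qquad dh=\ip{Y}{df}+O(h).
\end{equation}
Integrals are taken over $M^\circ$. Since $M$ is bi-Lipschitz to a sphere, the Sobolev and Poincar\'e inequalities hold for functions on it.

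\subsection{Regularity at the singular set}
The absence of obtuse angles is essential only for the next lemma. It enters through the spectrum of the links, as in the work of H.~Weiss \cite{Wei}.

\begin{lemma}\label{l:lip}
A bounded section with $df\in L^2$ and bounded weak tension field is Lipschitz and lies in $W^{2,2}_{\rm loc}(M^\circ)$.
\end{lemma}

\begin{proof}
Let $x\in M$, and let $B_r$, $r\leqslant r_x$, be the balls about $x$ that are cones with apex $x$. In Klein coordinates centred at $f_0(x)$, the section becomes a section $k$ of a flat orthogonal bundle of rank $3$. The equation $\Delta f=|df|^2f+\tau$ in $\EE^{3,1}$ becomes
$$
\dv(a\nabla k)=O(1),\qquad a=(1-|k|^2)^{-1}.
$$
Write $k=k'+k''$, where $k'$ is the component fixed by the holonomy. By De Giorgi's theorem $k'$ is H\"older continuous. Further, $\dv(a\nabla|k''|^2)\geqslant2|\nabla k''|^2-C$. For $m(r)=\sup_{B_r}|k''|^2$ this gives
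$$
m(r/4)\leqslant\frac Cr\int_{B_{r/2}}|\nabla k''|^2+Cr^2\leqslant C\bigl(m(r)-m(r/4)\bigr)+Cr^2.
$$
The first inequality combines the local maximum principle \cite[Ch.~8]{GT} with the Poincar\'e inequality for a bundle without parallel sections. The second follows from the lower bound for the Green function \cite{LSW}, applied to $m(r)-|k''|^2$. Thus $k$ and $a$ have oscillation at most $C(r/r_x)^\gamma$ on $B_r$, for some $\gamma\in(0,1)$.

Next let $v$ be a harmonic section of finite energy on a ball of the flat tangent cone at $x$. Near an edge with cone angle $\alpha\leqslant\pi$, its angular frequencies are $2\pi j/\alpha$ and $\pm1+2\pi j/\alpha$, $j\in\mathbb Z$. Each is zero or at least $1$ in absolute value, so $\nabla v$ is locally bounded along the open edges. If $v$ is homogeneous of degree $\nu>0$, then $|\nabla v|$ is subharmonic and homogeneous of degree $\nu-1$. Integration over the link gives $\nu(\nu-1)\geqslant0$, that is, $\nu\geqslant1$. Expanding a general $v$ in homogeneous sections, we conclude that the mean of $|\nabla v|^2$ over $B_r$ is non-decreasing in $r$.

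Let $A(r)^2$ be the mean of $|\nabla k|^2$ over $B_r$. Comparison of $k$ with the harmonic section having the same values on $\partial B_r$ gives
$$
A(r/2)\leqslant\bigl(1+C(r/r_x)^\gamma\bigr)A(r)+Cr.
$$
Hence $A(r)\leqslant C(A(r_x)+1)$. Apply this first at the vertices, then at the points of the edges, and then at the regular points. At each stage $B_{r_x}$ either has radius bounded below or lies in a ball of comparable radius that has already been treated. So $\nabla k$ is bounded. The coefficient $a$ is then Lipschitz, which gives the last assertion.
\end{proof}

Let $A$ and $B$ be $E$-valued $1$-forms, one of them compactly supported. We sum over repeated indices and write $f_i$ for the components of $df$. Both $M^\circ$ and $\LL^3$ have curvature $-1$, so two integrations by parts give
\begin{multline}\label{e:boch}
\int\ip{\dv A}{\dv B}=\int\ip{\nabla_iA_j}{\nabla_jB_i}-2\ip AB\\
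+\ip{df}A\ip{df}B-\ip{f_i}{A_j}\ip{f_j}{B_i}.
\end{multline}
Taking $A=df$ and $B=\zeta_k^2df$, we see that $\nabla df\in L^2$ in Lemma~\ref{l:lip}. Whenever $df\in W^{1,2}\subset L^6$, formula \eqref{e:boch} holds for all $A,B\in W^{1,2}$. Indeed, truncation and multiplication by $\zeta_k$ show that compactly supported forms are dense in $W^{1,2}$.

\subsection{The variational problem}
Let $0<\delta,\eta\leqslant1/2$. From now on $C$ denotes constants independent of $\delta$ and $\eta$. For a linear map $X$ between three-dimensional Euclidean spaces put
$$
R=(\delta^2+X^*X)^{1/2},\qquad\Phi=\log\det(\delta+R),\qquad W=\tr R-\delta\Phi.
$$
Choose orthonormal bases with $Xb_i=\lambda_ib_i'$, $\lambda_i\geqslant0$, and put
$$
r_i=\sqrt{\delta^2+\lambda_i^2},\quad c_i=\frac\delta{r_i},\quad s_i=\frac{\lambda_i}{r_i},\quad p_i=\frac{\lambda_i}{\delta+r_i},\quad\mu_i=s_i\lambda_i.
$$
Note that $s_i=p_i(1+c_i)$, $s_ip_i=1-c_i$ and $p_i\lambda_i=r_i-\delta$. The gradient of $W$ is $\Pi=X(\delta+R)^{-1}$, so $\Pi b_i=p_ib_i'$. For a variation with components $\dot X_i^k=\ip{\dot Xb_i}{b_k'}$, differentiation of $R^2$ and of $\Pi(\delta+R)=X$ gives
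\begin{equation}\label{e:der}
\ip{\dot\Pi b_i}{b_k'}=\frac{\dot X_i^k-p_ip_k\dot X_k^i}{r_i+r_k},\qquad
\dot\Phi=\sum_i\frac{p_i}{r_i}\dot X_i^i.
\end{equation}
In particular, $0<W''\leqslant1/\delta$.

We evaluate these functions at $X=df$, and put $\Pi_\eta=\Pi+\eta\,df$ and $\mathcal B=\sum_kW''(\nabla_kdf,\nabla_kdf)$. Since $(1-p_i^2)/(2r_i)\geqslant\delta/(2r_i^2)$, formulas \eqref{e:der} imply
\begin{equation}\label{e:B}
|\nabla\Pi|^2+|\nabla\Phi|^2\leqslant7\mathcal B/\delta.
\end{equation}

\begin{lemma}\label{l:min}
There is a section $f$ such that $h\leqslant C$, $\dv\Pi+\eta\tau=\delta Y$, and
\begin{equation}\label{e:est}
\int|df|+\mathcal B+\eta|\nabla df|^2+\delta|df|^2+\sum_{i\ne j}p_i\lambda_i\lambda_j^2\leqslant C.
\end{equation}
\end{lemma}

\begin{proof}
Minimize
$$
\mathcal E(f)=\int W(df)+\tfrac12\eta|df|^2+\delta h
$$
among the sections with $h\leqslant T$, where $T$ is large. A minimizer exists by the direct method, and comparison with $f_0$ gives $\int|df|+\eta|df|^2\leqslant C$.

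For $q\geqslant1$ the variation in the direction $-h^{q-1}Y$ respects the constraint. The operator $\Pi_\eta\,df^*$ is non-negative, so \eqref{e:Y} gives
$$
\int h^q\ip{\Pi_\eta}{df}\leqslant Cq\int h^q|\Pi_\eta|.
$$
As $\ip\Pi{df}\geqslant|df|-3$ and $|\Pi|\leqslant2$, we get $\int h^q|df|\leqslant Cq^2\int h^q$. By the Sobolev inequality, $\|h^q\|_{3/2}\leqslant Cq^3\|h^q\|_1$. Iteration yields $\sup h\leqslant C\int h$, so $h\geqslant C^{-1}\sup h$ on a set of measure at least $C^{-1}$.

On the other hand, $\int\log h\leqslant C$. Indeed, take a relatively compact smooth domain of the universal cover containing a ball and its translates by two meridians at a vertex. By the Poincar\'e inequality, $f$ is at bounded mean distance from a point $y\in\LL^3$ on this domain. Hence $y$ is moved a bounded distance by two non-trivial rotations with distinct intersecting axes, and so stays in a bounded set. The Poincar\'e inequality on $M$ now gives the claim. Therefore $h\leqslant C$. For large $T$ the constraint is inactive, and the Euler--Lagrange equation holds.

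To prove that $\nabla df\in L^2$, take a small $t>0$ and let $f_t$ minimize $\int|df_t|^2+t^{-1}\dist(f_t,f)^2$, at first under a constraint $h(f_t)\leqslant T'$. Put $\xi=\exp_{f_t}^{-1}f$. The function $h$ is convex along the fibres, so $-\ip\xi{Y(f_t)}\geqslant h(f_t)-h(f)$. The variation used above, with $q=1$, gives $\int(h(f_t)-h(f))\leqslant Ct\int h(f_t)$, whence
\begin{equation}\label{e:ht}
\int\bigl(h(f_t)-h(f)\bigr)\leqslant Ct.
\end{equation}
With general $q$ it bounds $h(f_t)$ independently of $T'$. So $\tau(f_t)=-\xi/t$ for large $T'$, and Lemma~\ref{l:lip} applies to $f_t$.

The function $W(df)$ is convex along geodesic homotopies. Indeed, in a parallel frame the differential satisfies the Jacobi equation $\ddot X=JX$ with $J\geqslant0$, and $\ip\Pi{JX}\geqslant0$. The same holds for $|df|^2$ and $h$, so $f$ minimizes $\mathcal E$ among all bounded sections. Convexity along the homotopy from $f_t$ to $f$ and \eqref{e:ht} give
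$$
t\int\ip{\dv\Pi_\eta(df_t)}{\tau(f_t)}\leqslant\delta\int\bigl(h(f_t)-h(f)\bigr)\leqslant Ct.
$$
By \eqref{e:boch} and the inequality $\int|df_t|^2\leqslant\int|df|^2$, the forms $\nabla df_t$ are bounded in $L^2$ as $t\to0$. Since $f_t\to f$, we obtain $\nabla df\in L^2$.

Finally, apply \eqref{e:boch} to $A=\Pi_\eta$ and $B=df$. Its left-hand side is $-\delta\int\ip{\nabla Y}{df}\leqslant C-\delta\int|df|^2$, and \eqref{e:est} follows.
\end{proof}

\subsection{A pointwise inequality}
Consider the isometric embedding of bundles
$$
U=(\delta R^{-1},s)\colon TM^\circ\to TM^\circ\oplus E,\qquad s=df\,R^{-1}.
$$
It is a smooth function of $df$. Put
$$
Z=U^*\dv U,\qquad V=\delta R^{-1}\nabla\Phi,\qquad
\mathcal Q=\ip{\nabla_iU_j}{\nabla_jU_i}-|\dv U|^2.
$$

\begin{lemma}\label{l:alg}
We have $Z=-V+s^*\dv\Pi$ and, with absolute constants $c_*>0$ and $C$,
$$
\mathcal Q\geqslant c_*|\dv U|^2-\sum_k(1.55-c_k)V_k^2-C|\dv\Pi|^2.
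$$
\end{lemma}

\begin{proof}
The vectors $U_k=(c_kb_k,s_kb_k')$ and $N_k=(-s_kb_k,c_kb_k')$ form an orthonormal basis. Let $H_{ij}^k=H_{ji}^k$ be the components of $\nabla df$. Differentiating $UR=(\delta,df)$, we find (without summation)
$$
\ip{\nabla_iU_j}{N_k}=\frac{c_kH_{ij}^k}{r_j},\qquad
\ip{\nabla_iU_j}{U_k}=\frac{s_kH_{ij}^k-s_jH_{ik}^j}{r_j+r_k}.
$$
Consider the terms of $\ip{\nabla_iU_j}{\nabla_jU_i}$ with $i\ne j$. Their $N_k$-parts are non-negative. Their $U_k$-parts vanish unless $i,j,k$ are distinct. With $x_k=s_kH_{ij}^k$ for $\{i,j,k\}=\{1,2,3\}$, these parts add up to
$$
2\,\frac{r_1(x_2-x_3)^2+r_2(x_3-x_1)^2+r_3(x_1-x_2)^2}{(r_1+r_2)(r_2+r_3)(r_3+r_1)}\geqslant0.
$$
Hence $\mathcal Q\geqslant q_1+q_2+q_3$, where $q_k$ collects the $N_k$- and $U_k$-parts of $\sum_i|\nabla_iU_i|^2-|\dv U|^2$. By symmetry it is enough to consider $k=1$.

Put $w_i=\ip{\nabla_iU_i}{N_1}$, $y_i=\ip{\nabla_iU_i}{U_1}$ and $D_i=\ip{\nabla_i\Pi_i}{b_1'}$. Then $y_1=0$ and $y_2+y_3=Z_1$, the sum $D=\sum D_i$ is the first component of $\dv\Pi$, and
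$$
q_1=\sum w_i^2-\Bigl(\sum w_i\Bigr)^2+y_2^2+y_3^2-Z_1^2.
$$
The formulas above and \eqref{e:der} give
$$
s_1D_i-y_i=c_1\frac{p_i}{r_i}H_{1i}^i,\qquad w_i=(1+c_i)D_i-p_1y_i.
$$
Summing the first relation, we get $s_1D-Z_1=V_1$, which is the first assertion. The second relation gives
\begin{equation}\label{e:con}
\sum g_i(w_i+p_1y_i)=D,\qquad g_i=(1+c_i)^{-1}\in[\tfrac12,1].
\end{equation}

Write $g_{2,3}=g\pm\beta$ and $y_{2,3}=(Z_1\pm z)/2$, so that $|\beta|\leqslant1/4$. The form $(\sum w_i)^2-\sum w_i^2$ has signature $(1,2)$. The value of the dual form on $(g_1,g_2,g_3)$ is
$$
\Delta=\tfrac12\Bigl(\sum g_i\Bigr)^2-\sum g_i^2=2g_1g-\tfrac12g_1^2-2\beta^2.
$$
Since $1+p_1^2=2g_1$, we have
$$
\Delta-2p_1^2\beta^2=g_1(2g-\tfrac12g_1-4\beta^2)\geqslant g_1(2g-\tfrac34)\geqslant g_1g^2>0.
$$
We apply the reverse Cauchy--Schwarz inequality together with \eqref{e:con}, and then minimize over $z$:
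$$
q_1\geqslant\frac{z^2-Z_1^2}2-\frac{(D-p_1gZ_1-p_1\beta z)^2}\Delta
\geqslant-\frac{Z_1^2}2-\frac{(D-p_1gZ_1)^2}{g_1g^2}.
$$
As $p_1^2/g_1=1-c_1$ and $|Z_1|\leqslant|V_1|+|D|$, this gives
\begin{equation}\label{e:q1}
q_1\geqslant-(1.51-c_1)V_1^2-CD^2.
\end{equation}

Also, by \eqref{e:con}, $\sum w_i+p_1Z_1-\frac43D=\sum(1-\frac43g_i)(w_i+p_1y_i)$. The square of the right-hand side is at most $\frac59(\sum w_i^2+\sum y_i^2)$. Hence $(\sum w_i)^2\leqslant\frac23(\sum w_i^2+\sum y_i^2)+C(Z_1^2+D^2)$, and
\begin{equation}\label{e:q2}
q_1\geqslant\tfrac12\Bigl(\sum w_i\Bigr)^2+\tfrac12Z_1^2-C(V_1^2+D^2).
\end{equation}
A convex combination of \eqref{e:q1} and \eqref{e:q2}, with a small weight on \eqref{e:q2}, proves the lemma.
\end{proof}

\subsection{The bound for the Jacobian}
Let $f$ be as in Lemma~\ref{l:min}, and put $S=\sum_{i<j}\mu_i\mu_j$. Let $g\geqslant0$ be a bounded function in $W^{1,2}$. Apply \eqref{e:boch} to the two components of $A=U$ and $B=gU$; for the first component, $f$ is replaced by the developing map. Since $\ip{\nabla_iU_j}{U_i}=-Z_j$, the sum of the two identities is
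$$
2\int\ip Z{\nabla g}=\int g\Bigl(\mathcal Q-6+\sum_{i\ne j}c_ic_j+2S\Bigr).
$$
Substitute $Z=-V+s^*(\delta Y-\eta\tau)$. By \eqref{e:Y},
$$
\int\ip Y{s\nabla g}=-\int g\bigl(\ip{\nabla Y}s+\ip Y{\dv s}\bigr)
\leqslant\int g\Bigl(-\sum\mu_i+C+C|\dv U|\Bigr).
$$
Put $\Psi=S+\delta\sum\mu_i-3-C_0\delta$. If $C_0$ is a sufficiently large constant, Lemma~\ref{l:alg} now gives
\begin{equation}\label{e:main}
\int g\Psi+\ip V{\nabla g}-\frac g2\sum_k(1.55-c_k)V_k^2\leqslant C\int\eta^2g|\tau|^2+\eta|\tau||\nabla g|.
\end{equation}

Let $\eta$ be small and $\Lambda=\eta^{-3/4}$. We take $g=\psi(\Phi)G(\Phi)\chi^2$. Here $\psi$ is a non-decreasing Lipschitz function with values in $[0,1]$,
$$
G(\Phi)=\bigl(e^{-\Phi}+(10\Lambda)^{-2}\bigr)^{-0.32},
$$
and $\chi$ is a fixed cut-off function of $|df|/\Lambda$, equal to $1$ for $|df|\leqslant\Lambda/4$ and to $0$ for $|df|\geqslant\Lambda/2$.

Where $\chi\ne0$, we have $e^\Phi\leqslant\Lambda^2/c_k$ for each $k$, and so $G'/G\geqslant0.32\,c_k/(c_k+0.01)$. Moreover, $\ip V{\nabla\Phi}=\sum V_k^2/c_k$ and $(c_k+0.01)(1.55-c_k)\leqslant0.78^2<0.61$. The integrand on the left of \eqref{e:main} is therefore at least
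$$
g\Psi+0.01\,g|V|^2-2\psi G\chi|V||\nabla\chi|\geqslant g\Psi-100\,G|\nabla\chi|^2.
$$
By \eqref{e:B} and \eqref{e:est},
$$
G\leqslant C\eta^{-0.48},\quad\|\nabla\chi\|_2^2\leqslant C\eta^{1/2},\quad\|\eta\tau\|_2\leqslant C\eta^{1/2},\quad\|\nabla\Phi\|_2^2\leqslant C/\delta.
$$
Consequently, $\int g\Psi\leqslant C(\delta,\psi)\,\eta^{0.02}$.

Since $\mu_i\leqslant\delta+r_i\leqslant\mu_i+2\delta$, we have
\begin{equation}\label{e:phi}
\mu_1\mu_2\mu_3\leqslant e^\Phi\leqslant\mu_1\mu_2\mu_3+2\delta S+4\delta^2\sum\mu_i+8\delta^3.
\end{equation}
Also $\mu_1\mu_2\mu_3\leqslant(S/3)^{3/2}$. So there is a constant $C_1$ such that $\Psi>0$ wherever $e^\Phi>1+C_1\delta$. In particular, $g\Psi\geqslant-C$.

Now fix $\delta$ and let $\eta\to0$. By \eqref{e:B} and \eqref{e:est}, $f$ and $\Pi$ are bounded in $W^{1,2}$, so a subsequence of them converges almost everywhere. The map $X\mapsto\Pi$ is a homeomorphism onto the open unit ball of the operator norm, and $\liminf|df|<\infty$ almost everywhere by Fatou's lemma. Hence $df$ also converges almost everywhere. The limit section $f_\delta$ satisfies $h\leqslant C$, $\dv\Pi=\delta Y$ and, again by Fatou's lemma,
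\begin{equation}\label{e:lim}
\int|df_\delta|+\sum_{i\ne j}p_i\lambda_i\lambda_j^2\leqslant C,\qquad
\int\psi(\Phi)e^{0.32\Phi}\Psi\leqslant0.
\end{equation}
Choose $\psi$ to be positive exactly where $e^\Phi>1+C_1\delta$. We get $e^\Phi\leqslant1+C_1\delta$ almost everywhere. Since $e^\Phi=\prod(\delta+r_i)$, the section $f_\delta$ is Lipschitz and
\begin{equation}\label{e:jac}
|\det df_\delta|\leqslant e^\Phi\leqslant1+C_1\delta.
\end{equation}
Letting $\delta\to0$, we obtain $\vol\rho\leqslant\vol M$.

\subsection{The case of equality}
Suppose that $\vol\rho=\vol M$, and let $\delta\to0$. By \eqref{e:jac}, $\det df_\delta$ and $e^\Phi$ tend to $1$ in $L^1$. By \eqref{e:lim} with $\psi=1$,
$$
\int e^{0.32\Phi}\Bigl(S+\delta\sum\mu_i\Bigr)\leqslant3\vol M+o(1).
$$
Together with \eqref{e:phi}, this shows that $\mu_1\mu_2\mu_3\to1$ in measure. As $S\geqslant3(\mu_1\mu_2\mu_3)^{2/3}$, it then shows that $S\to3$ in measure. Hence each $\mu_i$, and each $\lambda_i$, tends to $1$ in measure. Thus $\Pi-\cof df_\delta\to0$ in measure, where $\cof$ denotes the cofactor matrix.

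Order the singular values so that $\lambda_1\geqslant\lambda_2\geqslant\lambda_3$. From $p_2\geqslant\lambda_2/(1+\lambda_2)$ we get $(\lambda_1\lambda_2)^{3/2}\leqslant1+2p_2\lambda_2\lambda_1^2$. By \eqref{e:lim}, $\cof df_\delta$ is bounded in $L^{3/2}$, and so $\Pi-\cof df_\delta\to0$ in $L^1$.

The volume does not change when $f_\delta$ is moved along $Y$, that is, $\int\ip{\cof df_\delta}{\nabla Y}=0$. Also $\int\ip\Pi{\nabla Y}=-\delta\int|Y|^2\leqslant0$. Subtracting and using \eqref{e:Y}, we find
$$
\int h\Bigl(\sum(r_i-\delta)-3\det df_\delta\Bigr)\leqslant C\int|\Pi-\cof df_\delta|\longrightarrow0.
$$
The integrand on the left is bounded below and tends to $0$ in measure. Hence it tends to $0$ in $L^1$, and $\lambda_1\to1$ in $L^1$.

A subsequence of $f_\delta$ therefore converges in $L^1$ to a $1$-Lipschitz section $f$. Since $\int\det df=\vol\rho=\vol M$, its differential is an orientation-preserving isometry almost everywhere. By Liouville's theorem in the form due to Yu.\,G.~Reshetnyak \cite{Res}, such a map is a local isometry. So $f$ is the developing map followed by a motion of $\LL^3$, and this motion conjugates $\rho_0$ to $\rho$. Theorem~\ref{t3} is proved.

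\section{Galois conjugates of polygons and polyhedra}\label{s5}

In this section $F$ is an acute-angled polyhedron of dimension $2$ or $3$, and $\sigma$ is an automorphism of $\CC$ with the following properties: it fixes $i$ and $\exp(i\varphi)$ for all angles $\varphi$ of $F$, and every element of $\QQ(F)$ has a finite $\sigma$-orbit of odd length. In particular,
\begin{equation}\label{e:odd}
\parbox{0.8\textwidth}{$\sigma$ fixes every element of $\QQ(F)$ that is a root of a non-zero polynomial of degree at most $2$ with $\sigma$-fixed coefficients.}
\end{equation}
An edge $e$ is called \textit{moved} if $\sigma(x_e)\ne x_e$.

\subsection{Polygons}

\begin{lemma}\label{l:three}
If a polygon has at most three moved sides, then it has none.
\end{lemma}

\begin{proof}
Choose three sides $e_1,e_2,e_3$, with normals $u_1,u_2,u_3$, that include all the moved ones. Any two of them are joined by a boundary arc without moved sides. By \S\,\ref{ss:not}, $\sigma$ fixes $(u_2,u_3)$, the coordinates of $u_2$ in the flag basis at one end of $e_1$, and those of $u_3$ in the flag basis at the other end. In isotropic coordinates on $u_1^\perp$ we get
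$$
(u_2,u_3)=(u_1,u_2)(u_1,u_3)+\alpha x_{e_1}+\beta x_{e_1}^{-1}
$$
with $\sigma$-fixed $\alpha$ and $\beta$. Since $|(u_1,u_j)|\ne1$ for $j=2,3$, the projections of $u_2$ and $u_3$ to $u_1^\perp$ have non-zero squares, so $\alpha\beta\ne0$. By \eqref{e:odd}, the side $e_1$ is not moved. The same applies to $e_2$ and $e_3$.
\end{proof}

\subsection{Three-dimensional polyhedra}
We shall compare the volumes of representations that agree on a boundary. This device was used by N.~Dunfield \cite{Dun}, and by I.~Agol and F.~Vargas Pallete \cite{AV}, to prove that restriction of characters to the boundary is birational.

\begin{proposition}\label{p1}
Let $N$ be an integer, and let $\Theta_1\subset(0,\pi/2]$ be a finite set of angles with algebraic cosines. There is a number field $K_1$ with the following property. If $\dim F=3$, if $\sigma$ is the identity on $K_1$, and if $F$ has at most $N$ moved edges, all with dihedral angles in $\Theta_1$, then $F$ has no moved edges.
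\end{proposition}

\begin{proof}
Suppose that there are moved edges. Let $M$, $\Sigma$ and $\rho_0$ be constructed from $F$ as in Theorem~\ref{t3}. Regard $M$ as the suspension of the sphere $\partial F$. Let $M_0$ be a regular neighbourhood of the suspension of the graph in $\partial F$ dual to the moved edges, and let $M_1$ be the closure of its complement. Thus $M_1$ is a regular neighbourhood of the union of all vertices, all unmoved edges, and all facets without moved edges. The set $\Sigma\cap M_0$ consists of one arc for each moved edge.

Double $M_0$ along its boundary. We obtain a closed manifold $\widehat M$ with a link $\widehat\Sigma$, whose components are labelled by angles from $\Theta_1$. These data are determined by a labelled graph on the sphere with at most $N$ edges and no isolated vertices, so there are only finitely many possibilities for them. Each gives a variety $\mathcal V$ as in Lemma~\ref{l:const}, defined over a number field. Let $K_1$ be a number field over which all irreducible components of all these varieties are defined.

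In an oriented flag basis, the holonomy of a loop in $M_1\setminus\Sigma$ is a product of translations along unmoved edges, rotations about coordinate axes through angles of $F$, and half-turns about these axes. These motions are conjugate in $\PGL_2(\QQ(i))$ to $z\mapsto x_e^{\pm1}z$, $z\mapsto e^{\pm i\varphi}z$ and $z\mapsto-z$. So the flat bundle of $\rho_0$ has an atlas in which the transition matrices over $M_1\setminus\Sigma$ are fixed by $\sigma$. Consequently, the bundles of the representations $\rho_j=\sigma^j\circ\rho_0$, $j\in\mathbb Z$, are identified over $M_1\setminus\Sigma$. In particular, Theorem~\ref{t3} applies to each $\rho_j$.

Put the bundle $\rho_j$ on one half of $\widehat M$ and $\rho_{j+1}$ on the other, and glue them by this identification. We obtain $\nu_j\in\mathcal V$, with $\nu_j=\sigma^j\circ\nu_0$. Using sections that agree over $M_1$, we see that
$$
\vol\nu_j=\vol\rho_j-\vol\rho_{j+1}.
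$$
Since $\sigma$ preserves each irreducible component of $\mathcal V$, Lemma~\ref{l:const} gives $\vol\nu_{-1}=\vol\nu_0$, that is,
$$
\vol\rho_{-1}+\vol\rho_1=2\vol\rho_0=2\vol M.
$$
By Theorem~\ref{t3}, $\rho_1$ is conjugate to $\rho_0$.

The image of $\rho_0$ contains the product of the reflections in any two facets $A$, $B$ of $F$, and for this element $\tr^2/\det=4(u_A,u_B)^2$. Hence $\sigma$ fixes $(u_A,u_B)^2$, and by \eqref{e:odd} it fixes $(u_A,u_B)$. Let $A$ and $B$ be the facets that meet an edge $e$ only at its two ends. In the flag bases at these ends we find $(u_A,u_B)=\alpha+\beta(x_e+x_e^{-1})$, where $\alpha$ and $\beta$ are fixed by $\sigma$. Here $\beta\ne0$, because $A$ and $B$ cross the line of $e$. By \eqref{e:odd} no edge is moved, a contradiction.
\end{proof}

\section{Constructibility and proofs of Theorems~\ref{t1} and~\ref{t2}}

\subsection{Dimension four}

\begin{proposition}\label{p2}
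If the angles in $\Theta$ have algebraic cosines, then all admissible polyhedra in $\LL^4$ are constructible over one number field.
\end{proposition}

\begin{proof}
Let $P$ be admissible. Its dihedral angles at ridges that are not narrow belong to a finite set. At a vertex of a narrow ridge, the four facets split into two mutually orthogonal pairs, by Lemma~\ref{l:nar}(i). So there is a finite set $\Theta_1$ of angles with algebraic cosines, depending only on $\Theta$, such that:

1)~every angle of $P$ at a vertex lies in $\Theta_1$ or is the angle of a narrow ridge through that vertex;

2)~the dihedral angle of a facet $F$ at an edge $e$ lies in $\Theta_1$, unless $e=F\cap R$ for a narrow ridge $R$ to which $F$ is transversal.

Let $K_1$ be given by Proposition~\ref{p1} for $\Theta_1$ and $N=N_0^2$. Let $K$ be generated by $K_1$, $i$, and the numbers $\exp(i\varphi)$, $\varphi\in\Theta_1$.

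Each facet of $P$ is determined by its combinatorial type and its angles, so the numbers $x_e$ are algebraic by the Tarski--Seidenberg theorem. Let $L$ be a finite Galois extension of $K$ that contains $\QQ(P)$. We shall show that every $\sigma\in\operatorname{Gal}(L/K)$ of odd order is the identity on $\QQ(P)$. This suffices, because such elements generate a normal subgroup whose quotient is a $2$-group.

Extend $\sigma$ to $\CC$. As before, an edge $e$ is moved if $\sigma(x_e)\ne x_e$. A narrow ridge with angle $\theta$ is called \textit{moved} if $\sigma$ does not fix $\exp(i\theta)$. Call a facet \textit{unstable} if it contains a moved edge or meets a moved ridge. We must show that there are no unstable facets. Suppose that there are, fix an interior point $O$, and let $F$ be an unstable facet with the largest $d(F)$.

\emph{No narrow ridge meeting $F$ is moved.} Let $R=F_1\cap F_2$ be such a ridge, with angle $\theta$. The facets $C_j$ of Lemma~\ref{l:nar}(ii) are farther from $O$ than $F$, so they are not unstable. They contain an edge path from $F_1$ to $F_2$. The edges of this path are not moved and, by 1), $\sigma$ fixes $\exp(i\varphi)$ for all angles $\varphi$ at its vertices. By \S\,\ref{ss:not}, $\sigma$ fixes $(u_{F_1},u_{F_2})=-\cos\theta$. Having odd order, it fixes $\exp(i\theta)$.

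It follows from 1) that $F$ and its two-dimensional faces satisfy the assumptions of \S\,\ref{s5}.

\emph{If $F$ is transversal to a narrow ridge $R=F_1\cap F_2$, then the edge $e=F\cap R$ is not moved.} Suppose that case (a) of Lemma~\ref{l:nar}(iii) holds. If a side $F\cap F_1\cap G$ of the polygon $F\cap F_1$ is moved, then $G$ is unstable, and so $G$ meets $R$. Either $G=F_2$, or $G$ is transversal to $R$ and adjacent to $F$. In the second case the Gram matrix of $F_1,F_2,F,G$ is positive definite, so $G$ passes through an end of $e$. Thus $F\cap F_1$ has at most three moved sides, and Lemma~\ref{l:three} applies to it.

Suppose that case (b) holds. Then at most three transversal facets are unstable, and $R$ has at most three moved sides. The angles of $R$ are dihedral angles between transversal facets. If two such facets formed a moved ridge, both would be unstable. Neither could be $F$, by the previous step, and so they and $F$ would contradict (b). Hence Lemma~\ref{l:three} applies to $R$. In both cases $e$ is not moved.

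By 2), all moved edges of $F$ now have dihedral angles in $\Theta_1$. Each of them is the intersection of $F$ with two unstable facets, and by Lemma~\ref{l:nik} at most $N_0$ unstable facets are adjacent to $F$. So $F$ has at most $N$ moved edges, and by Proposition~\ref{p1} it has none. Since $F$ meets no moved ridge, it is not unstable. This contradiction proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}
Let $P\subset\LL^n$ be a compact Coxeter polyhedron, $n\geqslant4$. By \cite{Vin84}, $n\leqslant29$. The facets through a vertex form an elliptic Coxeter diagram. An angle of $P$ at this vertex is cut out on a face by two of these facets. It is a right angle if they lie in different components of the diagram, and otherwise it is determined by their component. Apart from the dihedral diagrams, only finitely many components can occur. So there is a finite set $\Theta$ of angles with algebraic cosines, independent of $P$, such that every angle of $P$ lies in $\Theta$ or is the angle $\pi/m$ of a dihedral component.

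Thus the four-dimensional faces of $P$ are admissible. Every edge of $P$ lies in one of them. The angle of a dihedral component is also a dihedral angle of one of them, namely of any four-dimensional face through the vertex that lies in neither facet of the component. It remains to adjoin the numbers $\exp(i\varphi)$, $\varphi\in\Theta$, to the field given by Proposition~\ref{p2}. Theorem~\ref{t1} is proved.

\subsection{Proof of Theorem~\ref{t2}}
We may assume that the field $K$ of Theorem~\ref{t1} is Galois over $\QQ$. For any subfield $k\subset\QQ(P)$, the degree $[k:k\cap K]=[kK:K]$ is a power of $2$. Hence the odd part of $[k:\QQ]$ divides $[K:\QQ]$, and $k\subset K$ if $[k:\QQ]$ is odd. Applied to the ground field, this proves (i).

Let $\pi/m$ be a dihedral angle of $P$, and let $p^j$, $j\geqslant1$, be a power of an odd prime dividing $m$. Then $\QQ(P)$ contains the cyclotomic field of conductor $p^j$. Its largest subfield of odd degree lies in $K$. The degree of this subfield is the odd part of $(p-1)p^{j-1}$, which exceeds $1$ unless $j=1$ and $p$ is a Fermat prime. Apart from that case, $p$ ramifies in $K$ and $p^{j-1}\leqslant[K:\QQ]$. This leaves finitely many possibilities for $p^j$, and we take for $m_0$ their least common multiple. Theorem~\ref{t2} is proved.

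\end{document}
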